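\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,paralist}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dd}{\mathfrak{d}(\omega_1,\omega)}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\rs}{{\upharpoonright}}
\newcommand{\sub}{\subseteq}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\TP}{\mathsf{TP}}
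\newcommand{\SR}{\mathsf{SR}}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\Tr}{\mathsf{TH}}

\begin{document}

\title[Dominating families at $\omega_1$ and compactness]{Small dominating families at $\omega_1$ and compactness at $\omega_2$ and $\omega_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\dd$ be the cofinality of ${}^{\omega_1}\omega$. We show that under Chang's Conjecture, or just the failure of the Transversal Hypothesis, $\dd<\aleph_\omega$ implies $\dd=2^{\omega_1}$. No assumption on the continuum is needed. The same method shows that a non-regular ultrafilter on $\omega_1$ of character below $\aleph_\omega$ has character $2^{\omega_1}$. In contrast, the tree property and stationary reflection at $\omega_3$ are consistent with $\dd=\omega_2<2^{\omega}=2^{\omega_1}$, relative to a weakly compact cardinal.
\end{abstract}

\maketitle
\tableofcontents

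\section{Introduction}

Can a compactness principle prevent a cardinal invariant at $\kappa$ from being smaller than $2^\kappa$? Honzik and Stejskalov\'a \cite{HS} proved that the standard principles at $\kappa^{++}$ have no such effect on the ultrafilter number $\mathfrak u(\kappa)$ of a singular strong limit $\kappa$. They asked what happens with compactness at $\kappa^+$, and recalled the problem of making $\mathfrak u(\kappa)$ small at the successor of a regular cardinal. We study these matters at $\kappa=\omega_1$, where compactness at $\kappa^+$ turns out to impose a real restriction.

Our main invariant is $\dd$, the least size of a family $F\sub{}^{\omega_1}\omega$ such that every $f:\omega_1\to\omega$ is everywhere below a member of $F$. Eventual domination gives the same number (see \cite{Bre}). Jech and Prikry \cite{JP} asked whether $\dd<2^{\omega_1}$ is possible. They proved equality if $2^\omega\le\omega_2$, and also if $2^\omega<\min(2^{\omega_1},\aleph_{\omega_1})$. The parallel question for $\mathfrak u(\omega_1)$ is due to Kunen; see \cite{RS} for results at larger cardinals and \cite{BMS} for the related Tukey types. The counting argument of \cite{JP} says nothing about families of size less than the continuum. Our first theorem deals with this case.

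\begin{theorem}\label{th:A}
Let $\theta\ge\omega_2$ be a cardinal with $\cf([\theta]^{\omega_1},\sub)=\theta$.
\begin{compactenum}[(i)]
\item Suppose the Transversal Hypothesis fails, as it does under Chang's Conjecture or if $\omega_1$ carries a saturated ideal. If $\dd\le\theta$, then $2^{\omega_1}\le\theta$.
\item Suppose $U$ is a uniform ultrafilter on $\omega_1$ which is non-regular or disjoint from a saturated ideal. If $U$ has a base of size at most $\theta$, then $2^{\omega_1}\le\theta$.
\end{compactenum}
\end{theorem}

The assumption on $\theta$ holds for every $\omega_n$, $2\le n<\omega$. If there is no inner model with a measurable cardinal, it holds whenever $\cf(\theta)>\omega_1$, by the covering lemma \cite{DJ}. A diagonalization on $\omega_1$ disjoint copies of $\omega_1$ shows that $\cf(\dd)>\omega_1$. So Chang's Conjecture gives $\dd=2^{\omega_1}$ if $\dd<\aleph_\omega$, and also if there is no such inner model. We have not been able to remove the assumption on $\theta$, or to extend (ii) to all uniform ultrafilters under a compactness hypothesis.

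Our second theorem shows that the hypothesis of (i) cannot be dropped, and that the principles at $\kappa^{++}$ below cannot replace it.

\begin{theorem}\label{th:B}
Assume $\mathsf{GCH}$ and let $\lambda$ be weakly compact. There is a forcing extension in which $2^\omega=2^{\omega_1}=\omega_3=\lambda$ and:
\begin{compactenum}[(i)]
\item $\dd=\omega_2$.
\item The tree property and stationary reflection hold at $\omega_3$.
\end{compactenum}
\end{theorem}

The proof passes through a model of $\dd=\omega_2<2^\omega$, the inequality in the question of Jech and Prikry. That step uses no large cardinals. The reals are added by a version of Grigorieff forcing \cite{Gri} whose conditions have size $\omega_1$ and cohere modulo finite sets.

The closest earlier work concerns chains in $\mathcal P(\omega_1)$ modulo finite sets. Koszmider \cite{Kos} forced such chains of length $\omega_2$ by confining the finite errors to countable sets given in advance, and we borrow this idea. He also found that Chang's Conjecture obstructs his ccc construction. The proof of Theorem \ref{th:A} is related in spirit to this and to the non-existence results for chains in \cite{Sh10,Ina}. The collapse in Theorem \ref{th:B} is Mitchell's \cite{Mit}, with the Cohen part replaced by another forcing as in \cite{HS}.

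Section \ref{sec:prelim} collects the background, and Section \ref{sec:review} reviews the counting argument. Theorem \ref{th:A} is proved in Section \ref{sec:A}. Section \ref{sec:small} constructs the forcing for a small $\dd$, and Section \ref{sec:B} completes the proof of Theorem \ref{th:B}. Section \ref{sec:open} lists some questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\chi$ is a large regular cardinal and $e_\beta:\beta\to\omega$, for $\beta<\omega_1$, are fixed injections.

\subsection{Compactness properties}

The \emph{tree property} $\TP(\omega_3)$ says that there are no $\omega_3$-Aronszajn trees. \emph{Stationary reflection} $\SR(\omega_3)$ says that for each stationary $S\sub\omega_3\cap\cof({<}\omega_2)$ there is $\gamma<\omega_3$ of cofinality $\omega_2$ with $S\cap\gamma$ stationary in $\gamma$. \emph{Chang's Conjecture} $\CC$ says that each structure on $\omega_2$ in a countable language has an uncountable elementary substructure which meets $\omega_1$ in a countable set.

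By a \emph{saturated ideal} we mean a proper normal ideal $I$ on $\omega_1$, containing the countable sets, such that $\mathcal P(\omega_1)/I$ is $\omega_2$-cc. We write $I^+$ for $\mathcal P(\omega_1)\setminus I$. An ultrafilter on $\omega_1$ is \emph{regular} if it has an uncountable point-finite subfamily.

\begin{definition}
Let $\mathcal A$ be a family of uncountable subsets of $\omega_1$. $\Tr(\mathcal A)$ asserts that there are functions $h_i:A_i\to\omega$, $i<\omega_2$, with $A_i\in\mathcal A$, any two of which agree at only countably many points. The \emph{Transversal Hypothesis} $\Tr$ is $\Tr(\{\omega_1\})$.
\end{definition}

The following facts are classical. See \cite{BK} for (iii) and \cite{Kan} for (iv).

\begin{fact}\label{f:TH}
Let $U$ be a uniform ultrafilter on $\omega_1$.
\begin{compactenum}[(i)]
\item $\CC$ refutes $\Tr$.
\item If $I$ is a saturated ideal, then $\Tr(I^+)$ fails.
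\item If $\Tr(U)$ holds, then $U$ is regular.
\item If $U$ is non-regular, then it has a Rudin--Keisler image on $\omega_1$ which is non-regular and extends the club filter.
\end{compactenum}
\end{fact}

\begin{proof}
We recall the arguments for (i)--(iii). For (i), $\CC$ gives an uncountable $N\sub\omega_2$ and $\delta<\omega_1$ such that the integers $h_i(\delta)$, $i\in N$, are distinct. For (ii), there is $n$ such that $\omega_2$ many of the sets $h_i^{-1}(n)$ are in $I^+$, and these form an antichain.

For (iii), the $h_i$ are linearly ordered modulo $U$, so one of them, say $h$, has $\omega_1$ many predecessors. Restrict each of these to the set where it is below $h$, and remove a countable set from each domain so that no two agree anywhere. The resulting domains are in $U$, and each $\alpha$ lies in at most $h(\alpha)$ of them.
\end{proof}

\subsection{Branch lemmas and stationary sets}

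\begin{fact}\label{f:branch}
\leavevmode
\begin{compactenum}[(i)]
\item If $\gamma$ is regular and $\PP\times\PP$ is $\gamma$-cc, then $\PP$ adds no new cofinal branch to a tree of height $\gamma$ \textup{(see \cite{U13})}.
\item An $\omega_3$-Aronszajn tree remains Aronszajn after $\omega_2$-cc forcing \textup{(Kurepa; see \cite[Section 2.2]{HS})}.
\item Suppose $2^{\omega_1}\ge\omega_3$, $\PP$ is $\omega_2$-cc and $\T$ is $\omega_2$-closed. Then $\T$ adds no new cofinal branch to an $\omega_3$-tree over $V[\PP]$ \textup{(\cite[Lemma 6]{U12})}.
\item $\omega_2$-closed forcing preserves the stationarity of subsets of $\omega_3\cap\cof({<}\omega_2)$, since this set belongs to $I[\omega_3]$ \textup{(\cite{Sh91})}.
\end{compactenum}
\end{fact}

We also use Easton's lemma. If $\PP$ is $\omega_2$-cc and $\T$ is $\omega_2$-closed, then $\PP$ is $\omega_2$-cc in $V[\T]$, and $\T$ adds no $\omega_1$-sequences over $V[\PP]$.

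\subsection{Covering models}

Let $\theta$ be as in Theorem \ref{th:A}.

\begin{definition}
A \emph{$\theta$-model} is a set $M\prec H(\chi)$ of size $\theta$ such that $\theta+1\sub M$, $\langle e_\beta\mid\beta<\omega_1\rangle\in M$, and every subset of $M$ of size at most $\omega_1$ is included in an element of $M$ of size $\omega_1$.
\end{definition}

The union of any $\in$-chain of length $\omega_2$ of elementary submodels of size $\theta$, which include $\theta+1$ and contain the sequence of the $e_\beta$, is a $\theta$-model. Hence every subset of $H(\chi)$ of size at most $\theta$ is included in a $\theta$-model.

\section{A review of the counting argument}\label{sec:review}

The next lemma is essentially from \cite{JP}. It reduces Theorem \ref{th:A}(i) to a bound on the continuum.

\begin{lemma}\label{lm:JP}
Let $\theta$ be as in Theorem \ref{th:A}. If $\dd\le\theta$ and $2^\omega\le\theta$, then $2^{\omega_1}\le\theta$.
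\end{lemma}

\begin{proof}
Let $M$ be a $\theta$-model which includes ${}^{<\omega_1}2$ and a dominating family. We first check that every $f:\omega_1\to\omega_1$ is strictly below some $f^*:\omega_1\to\omega_1$ in $M$. Take $g:\omega_1\times\omega_1\to\omega$ in $M$ with $e_{f(\alpha)}(\xi)\le g(\alpha,\xi)$ for all $\alpha$ and $\xi<f(\alpha)$. Let $f^*(\alpha)$ be the least $\beta$ such that $g(\alpha,\cdot)$ is constant on an infinite subset of $\beta$. Since $e_{f(\alpha)}$ is injective, $f(\alpha)<f^*(\alpha)$.

By bounding the function $\alpha\mapsto e_{f^*(\alpha)}(f(\alpha))$, we now get a sequence of finite sets in $M$ whose $\alpha$-th term contains $f(\alpha)$.

Let $x\in{}^{\omega_1}2$. Its initial segments lie in an element of $M$ of size $\omega_1$. So there is a sequence $\langle S_\alpha\mid\alpha<\omega_1\rangle\in M$ of finite sets with $x\rs\alpha\in S_\alpha$ for all $\alpha$. Only finitely many members of ${}^{\omega_1}2$ have this property, because countably many of them are separated at some $\alpha<\omega_1$. Thus $x\in M$.
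\end{proof}

\section{Compactness at $\omega_2$}\label{sec:A}

We show that a family of size less than the continuum produces almost disjoint functions. We take a sequence of reals, none of which can be computed over $M$ from the preceding ones. The small family lets us improve any $\omega_1$ many correct guesses about this sequence, and the successive improvements give the functions.

\begin{lemma}\label{lm:main}
Let $M$ be a $\theta$-model and suppose $2^\omega>\theta$.
\begin{compactenum}[(i)]
\item If $M$ includes a dominating family in ${}^{\omega_1}\omega$, then $\Tr$ holds.
\item If $M$ includes a base of an ultrafilter $U$ which extends the club filter on $\omega_1$, then $\Tr(U)$ holds.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of all sequences of countable length of elements of ${}^\omega2$. Since $|M|<2^\omega$, we can choose $r:\omega_1\to{}^\omega2$ recursively so that
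\begin{equation}\label{eq:free}
r(\alpha)\neq\psi(r\rs\alpha)\quad\text{for all $\alpha<\omega_1$ and all $\psi:\mathcal S\to{}^\omega2$ in $M$.}
\end{equation}
A \emph{guess} is a function $\Phi\in M$ from $\mathcal S$ to the clopen subsets of ${}^\omega2$. It is \emph{correct for} a sequence $x$ if $x(\beta)\in\Phi(x\rs\beta)$ for all $\beta\in\dom x$.

We construct guesses $\Phi_i$ correct for $r$ and sets $A_i\sub\omega_1$, for $i<\omega_2$, such that whenever $j<i$,
\begin{equation}\label{eq:diff}
\Phi_i(r\rs\alpha)\ne\Phi_j(r\rs\alpha)\quad\text{for all sufficiently large $\alpha\in A_i$.}
\end{equation}
The set $A_i$ will be a club in case (i) and an element of $U$ in case (ii).

At step $i$, the covering property of $M$ gives a sequence $\langle\Theta_\xi\mid\xi<\omega_1\rangle\in M$ of guesses in which every $\Phi_j$, $j<i$, occurs. For $x\in\mathcal S$ of length $\alpha$, define the closed set
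\[
F(x)=\{s\in{}^\omega2\mid s\in\Theta_\xi(x)\text{ whenever $\xi<\alpha$ and $\Theta_\xi$ is correct for $x$}\}.
\]
Let $\psi(x)$ be the lexicographically least element of $F(x)$, or the zero sequence if $F(x)$ is empty. These definitions do not mention $r$, so $F,\psi\in M$.

Fix a club $C$ such that for $\xi<\alpha\in C$, if $\Theta_\xi$ is correct for $r\rs\alpha$, then it is correct for $r$. For $\alpha\in C$ the set $F(r\rs\alpha)$ contains $r(\alpha)$. Hence it also contains $\psi(r\rs\alpha)$, which is a different point by (\ref{eq:free}). For each $j<i$ we have $F(r\rs\alpha)\sub\Phi_j(r\rs\alpha)$ for all large $\alpha$. So (\ref{eq:diff}) will follow once
\begin{equation}\label{eq:cut}
F(r\rs\alpha)\not\sub\Phi_i(r\rs\alpha)\quad\text{for all $\alpha\in A_i$.}
\end{equation}

In case (i), use (\ref{eq:free}) to find $g:\omega_1\to\omega$ in $M$ such that $r(\alpha)$ and $\psi(r\rs\alpha)$ differ below $g(\alpha)$ for every $\alpha$. For $x$ of length $\alpha$ let
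\[
\Phi_i(x)=\{s\mid s\rs g(\alpha)\ne\psi(x)\rs g(\alpha)\}.
\]
This guess is correct for $r$, and the points $\psi(r\rs\alpha)$ witness (\ref{eq:cut}) with $A_i=C$.

In case (ii), let $n(x)$ be the least coordinate at which two members of $F(x)$ differ, or $0$ if there is none. There are $A\in U\cap M$ and $k<2$ such that $r(\alpha)(n(r\rs\alpha))=k$ for all $\alpha\in A$. Let $\Phi_i(x)=\{s\mid s(n(x))=k\}$ if the length of $x$ is in $A$, and $\Phi_i(x)={}^\omega2$ otherwise. This guess is correct for $r$, and (\ref{eq:cut}) holds with $A_i=A\cap C$.

This completes the construction. There are only countably many clopen sets, so in case (ii) the functions $\alpha\mapsto\Phi_i(r\rs\alpha)$ on $A_i$ witness $\Tr(U)$.

In case (i), for $\alpha\ge\min A_i$ let $h_i(\alpha)=(\beta,\Phi_i(r\rs\beta))$, where $\beta=\max(A_i\cap(\alpha+1))$. By (\ref{eq:diff}), any two of the $h_i$ eventually differ. For each $\alpha$ there are only countably many possible values. Coding them by integers, and extending each $h_i$ arbitrarily below $\min A_i$, we obtain $\Tr$.
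\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
(i) Lemma \ref{lm:main}(i) gives $2^\omega\le\theta$, and Lemma \ref{lm:JP} applies. The two sufficient conditions for the failure of $\Tr$ come from Fact \ref{f:TH}.

(ii) A Rudin--Keisler image of $U$ also has a base of size at most $\theta$. By Fact \ref{f:TH}, we may therefore assume in both cases that $U$ extends the club filter and $\Tr(U)$ fails. Lemma \ref{lm:main}(ii) gives $2^\omega\le\theta$. Thus there are $\theta$ many sets $Y$ of size $\omega_1$ such that every $x\in{}^{\omega_1}2$ has all its initial segments in one of them.

If $2^{\omega_1}>\theta$, a single $Y$ works for $\omega_3$ many $x$. Enumerating $Y$, we get $\omega_3$ many eventually different functions from $\omega_1$ to $\omega_1$. They are linearly ordered modulo $U$, so one of them, $f$, has $\omega_2$ many predecessors $f_i$. The functions $\alpha\mapsto e_{f(\alpha)}(f_i(\alpha))$, defined where $f_i(\alpha)<f(\alpha)$, witness $\Tr(U)$. This is a contradiction.
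\end{proof}

\section{Small dominating number}\label{sec:small}

In this section we assume $2^\omega=\omega_1$ and $2^{\omega_1}=\omega_2$, and $\lambda\ge\omega_2$ is any cardinal. We define a preparation $\C$, which produces a ccc algebra $B^*$, which in turn produces a poset $\Q$. The reals witnessing $2^\omega\ge\lambda$ are added by $\Q$.

\subsection{Definition of forcing}

Let $\Omega=\lambda\times\omega$, and call the sets $\{\xi\}\times\omega$ \emph{columns}. Partial functions from $\Omega$ to $2$ are viewed as sets of pairs. We write $\sub^*$ and $=^*$ for inclusion and equality modulo \emph{finite} sets.

A \emph{pattern} is a finite partial function $\sigma$ from $\Omega$ to $\{0,1,*\}$, and $u_\sigma$ denotes $\sigma^{-1}(*)$. For a partial function $p$, let $p[\sigma]$ be the partial function which agrees with $p$ outside $\dom\sigma$, agrees with $\sigma$ on $\dom\sigma\setminus u_\sigma$, and is undefined on $u_\sigma$.

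A family $\mathcal F$ of finite subsets of $\Omega$ is \emph{$p$-large} if for every finite $v$ some member of $\mathcal F$ is disjoint from $\dom p\cup v$. This is unaffected by finite changes of $p$.

\begin{definition}\label{def:C}
The conditions of $\C=\C_\lambda$ are the triples $a=(B_a,X_a,\dot p_a)$ such that:
\begin{itemize}
\item $B_a$ is a complete ccc Boolean algebra whose universe is a subset of $\omega_2$ of size at most $\omega_1$;
\item $X_a$ is a union of at most $\omega_1$ columns;
\item $\dot p_a$ is a $B_a$-name for a partial function from $X_a$ to $2$ which is undefined at infinitely many points of every column.
\end{itemize}
We identify $\dot p_a$ with the corresponding map $X_a\times2\to B_a$. Let $b\le a$ iff $B_a$ is a complete subalgebra of $B_b$, $X_a\sub X_b$, and for every $B_b$-generic $G$ we have $p_a\sub^*p_b$ and
\begin{equation}\label{eq:large}
\text{every $p_a$-large $\mathcal F\sub[X_a]^{<\omega}$ in $V[G\cap B_a]$ is $p_b$-large.}
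\end{equation}
\end{definition}

If $B_a=B_b$ and the names $\dot p_a,\dot p_b$ coincide on $X_a\cap X_b$, then
\[
a\cup b=(B_a,X_a\cup X_b,\dot p_a\cup\dot p_b)
\]
extends both $a$ and $b$. In particular, any column can be added to $X_a$.

\begin{lemma}\label{lm:cc}
$\C$ is $\omega_3$-cc.
\end{lemma}

\begin{proof}
Since $\omega_2^{\omega_1}=\omega_2$, among $\omega_3$ conditions there are $\omega_3$ whose sets $X_a$ form a $\Delta$-system, with root $R$. There are only $\omega_2$ possibilities for $(B_a,\dot p_a\rs R)$.
\end{proof}

The requirement (\ref{eq:large}) will be used through the following lemma.

\begin{lemma}\label{lm:real}
Let $b\le a$, let $t\in B_b$, and let $\tau$ be a pattern on $X_b$.
\begin{compactenum}[(i)]
\item Suppose $G$ is $B_a$-generic and $t\in B_b/G$. In $V[G]$ there is a partial function $r=^*p_a$ on $X_a$ such that for every finite $u\sub X_a\setminus\dom r$, some extension of $t$ in $B_b/G$ forces $r\sub\dot p_b[\tau]$ and $u\cap\dom\dot p_b[\tau]=\emptyset$.
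\item There is a countable set $K$ with the following property. Suppose $u\sub X_a\setminus K$ is finite, $s\in B_a$ forces $u\cap\dom\dot p_a=\emptyset$, and $s\wedge t\ne0$. Then some non-zero $t'\le s\wedge t$ forces $u\cap\dom\dot p_b=\emptyset$.
\end{compactenum}
\end{lemma}

\begin{proof}
(i) Work in $V[G]$. Strengthen $t$ so that for some finite $w\sub X_a$ it forces $p_a\rs(X_a\setminus w)\sub\dot p_b[\tau]$. Let $\mathcal F$ consist of the finite $u\sub X_a$ which $t$ forces to meet $\dom\dot p_b[\tau]$. By (\ref{eq:large}), $\mathcal F$ is not $p_a$-large. So there is a finite $v$, with $w\sub v\sub X_a$, such that no finite $u\sub X_a\setminus(\dom p_a\cup v)$ belongs to $\mathcal F$.

For each such $u$, choose an extension of $t$ which forces $u\cap\dom\dot p_b[\tau]=\emptyset$ and decides $\dot p_b[\tau]\rs v$. The sets $u$ form a directed family and there are finitely many possible decisions. Hence one decision $\rho$ occurs cofinally often. Put $r=\rho\cup p_a\rs(X_a\setminus v)$.

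(ii) Apply (i) with $\tau=\emptyset$ to get a $B_a$-name $\dot r$. By the ccc, there is a countable $K$ which includes the finite set $\dom r\setminus\dom p_a$ whenever $t\in B_b/G$. Given $u$ and $s$, take $G$ with $s\in G$ and $t\in B_b/G$. Then $u\cap\dom r=\emptyset$, and (i) provides $t'$.
\end{proof}

We say that a countable $K\sub X_b$ \emph{controls} $(a,b)$ if it satisfies (ii) for $t=1$ and it is forced that $\dot p_a\rs(X_a\setminus K)\sub\dot p_b$. By the ccc, every sufficiently large countable subset of $X_b$ controls $(a,b)$.

\subsection{Towers and their limits}

We next find lower bounds for suitable decreasing sequences of length at most $\omega_1$. Towers and their limits are defined, and Lemmas \ref{lm:ext}--\ref{lm:limit} are proved, by a simultaneous recursion on the length.

\begin{definition}\label{def:tower}
A \emph{tower} of length $\varepsilon\le\omega_1$ is a sequence $\langle(a_\alpha,K_\alpha)\mid\alpha<\varepsilon\rangle$, with $a_\alpha=(B_\alpha,X_\alpha,\dot p_\alpha)$, such that:
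\begin{compactenum}[(i)]
\item the $a_\alpha$ are decreasing in $\C$;
\item the $K_\alpha\sub X_\alpha$ form a continuous increasing sequence of countable sets, and $K_{\alpha+1}$ controls $(a_\alpha,a_{\alpha+1})$;
\item for limit $\delta<\varepsilon$, $a_\delta$ is the limit, as defined below, of the initial segment of length $\delta$;
\item if $\varepsilon=\omega_1$, then $\bigcup_\alpha K_\alpha=\bigcup_\alpha X_\alpha$.
\end{compactenum}
For $\alpha<\varepsilon$, let $\dot c_\alpha$ be a $B_\alpha$-name for $\bigcup_{\beta\le\alpha}p_\beta\rs(X_\beta\setminus K_\beta)$.
\end{definition}

The limit function will include every $c_\alpha$. Thus its finitely many errors with respect to $p_\alpha$ will lie in $K_\alpha$.

\begin{definition}\label{def:L}
Given a tower of length $\varepsilon$, the poset $\LL_\varepsilon$ consists of the triples $(\alpha,s,\sigma)$ such that $\alpha<\varepsilon$, $0\ne s\in B_\alpha$, $\sigma$ is a pattern on $X_\alpha$ which takes only the value $*$ outside $K_\alpha$, and
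\[
s\Vdash\dot c_\alpha\sub\dot p_\alpha[\sigma].
\]
We call $\alpha$ the \emph{index}. Let $(\beta,t,\tau)\le(\alpha,s,\sigma)$ iff $\beta\ge\alpha$, $t\le s$, $\tau\supseteq\sigma$ and $t\Vdash\dot p_\alpha[\sigma]\sub\dot p_\beta[\tau]$.
\end{definition}

Note that the middle coordinate of a condition can be strengthened freely.

\begin{lemma}\label{lm:ext}
Let $\alpha\le\beta<\varepsilon$.
\begin{compactenum}[(i)]
\item It is forced that $c_\beta$ is a function, $c_\beta\sub^*p_\beta$, and $c_\beta$ coincides with $p_\beta$ outside $K_\beta$. Moreover $c_\alpha\sub c_\beta$, and these two coincide on $K_\alpha$.
\item Every condition with index $\alpha$ has an extension with index $\beta$.
\end{compactenum}
\end{lemma}

Before the proof, we use the lemma to define the limit of a tower of limit length $\varepsilon$. For an $\LL_\varepsilon$-generic $H$, let $G_\alpha$ consist of those $s\in B_\alpha$ such that $t\le s$ for some $(\beta,t,\tau)\in H$ with $\beta\ge\alpha$. By (ii), $G_\alpha$ is $B_\alpha$-generic. Every non-zero $s\in B_\alpha$ can belong to $G_\alpha$: if $s'\le s$ decides the finite set $c_\alpha\setminus p_\alpha$ to be $\sigma$, then $(\alpha,s',\sigma)$ is a condition. So the maps $s\mapsto\|s\in\dot G_\alpha\|$ are coherent complete embeddings into the completion $B_\varepsilon$ of $\LL_\varepsilon$. We treat them as inclusions.

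The \emph{limit} of the tower is $a_\varepsilon=(B_\varepsilon,X_\varepsilon,\dot p_\varepsilon)$, where
\[
X_\varepsilon=\bigcup_{\alpha<\varepsilon}X_\alpha,\qquad p_\varepsilon=\bigcup\{p_\alpha[\sigma]\mid(\alpha,s,\sigma)\in H\}.
\]
As an element of $B_\varepsilon$, a condition $(\alpha,s,\sigma)$ is below $s$, and
\begin{equation}\label{eq:forces}
(\alpha,s,\sigma)\Vdash\dot p_\alpha[\sigma]\sub\dot p_\varepsilon\ \text{ and }\ u_\sigma\cap\dom\dot p_\varepsilon=\emptyset.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lm:ext}]
The last sentence of (i) follows from the definition of $c_\beta$. We prove the rest by induction on $\beta$; the case $\beta=0$ is clear. Observe that (i) at $\alpha$ implies, for each condition $(\alpha,s,\sigma)$,
\begin{equation}\label{eq:outside}
s\Vdash\text{``$\dot p_\alpha[\sigma]$, $\dot p_\alpha$ and $\dot c_\alpha$ coincide outside $K_\alpha$''.}
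\end{equation}

Consider the step from $\beta$ to $\beta+1$. We have $c_{\beta+1}=c_\beta\cup p_{\beta+1}\rs(X_{\beta+1}\setminus K_{\beta+1})$. Outside $K_{\beta+1}$, control gives $c_\beta\sub p_\beta\sub p_{\beta+1}$. This proves (i).

For (ii) it suffices to extend a condition $(\beta,s,\sigma)$. By (\ref{eq:outside}), $s$ forces that $u_\sigma\setminus K_{\beta+1}$ misses $\dom\dot p_\beta$. By control, some $t\le s$ in $B_{\beta+1}$ forces that it misses $\dom\dot p_{\beta+1}$. Strengthen $t$ to decide the finite set $\rho=p_\beta[\sigma]\setminus p_{\beta+1}$; its domain lies in $K_{\beta+1}$. Put $\tau=\sigma\cup\rho$. Then $t$ forces that $p_{\beta+1}[\tau]$ includes $p_\beta[\sigma]$ and coincides with $p_{\beta+1}$ outside $K_{\beta+1}$. Hence it includes $c_{\beta+1}$, and $(\beta+1,t,\tau)$ is the required extension.

Let $\beta$ be a limit. The generic filter for $\LL_\beta$ contains conditions with cofinally many indices. So $p_\beta$ includes $\bigcup_{\alpha<\beta}c_\alpha$, and by (\ref{eq:outside}) the two coincide outside $K_\beta$. Thus $c_\beta=\bigcup_{\alpha<\beta}c_\alpha\sub p_\beta$, which gives (i). Finally, if $\ell=(\alpha,s,\sigma)$ with $\alpha<\beta$, then $\ell$ is an element of $B_\beta$ which forces $\dot p_\beta[\sigma]=\dot p_\beta$. By (\ref{eq:forces}), $(\beta,\ell,\sigma)$ is a condition extending $\ell$.
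\end{proof}

The next lemma is the main step of the construction.

\begin{lemma}\label{lm:ccc}
For every tower of limit length $\varepsilon\le\omega_1$, the poset $\LL_\varepsilon$ is ccc.
\end{lemma}

\begin{proof}
Suppose first that $\varepsilon<\omega_1$. Among uncountably many conditions there are two, $(\alpha,s,\sigma)$ and $(\alpha,s',\sigma')$, with $\sigma\rs K_\alpha=\sigma'\rs K_\alpha$ and $s\wedge s'\ne0$. By (\ref{eq:outside}), $(\alpha,s\wedge s',\sigma\cup\sigma')$ extends both.

Now let $\varepsilon=\omega_1$. Let $A$ be a maximal antichain, and let $D$ be the set of conditions below a member of $A$. Take a countable $N\prec H(\chi)$ containing $A$ and the tower, and put $\delta=N\cap\omega_1$. Then $N\cap X_{\omega_1}=K_\delta$. Also $D\cap N\sub\LL_\delta$, since $\LL_\delta$ is the suborder of conditions with index below $\delta$. We show that $D\cap N$ is predense in $\LL_{\omega_1}$, which gives $A\sub N$.

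\begin{claim}\label{cl:1}
$D\cap N$ is predense in $\LL_\delta$.
\end{claim}

\begin{proof}
Let $(\alpha,s,\sigma)\in\LL_\delta$. Put $\sigma_0=\sigma\rs K_\delta$ and $u=\dom\sigma\setminus K_\delta$. By (\ref{eq:outside}), $s$ forces $u\cap\dom\dot p_\alpha=\emptyset$ and $\dot p_\alpha[\sigma]=\dot p_\alpha[\sigma_0]$. Let $s_0=\|\dot c_\alpha\sub\dot p_\alpha[\sigma_0]\|$. Then $s\le s_0$ and $(\alpha,s_0,\sigma_0)\in N$.

Consider the extensions $(\beta,t,\tau)\in D$ of $(\alpha,s_0,\sigma_0)$. The projections of their middle coordinates to $B_\alpha$ have supremum $s_0$. As $B_\alpha$ is ccc, countably many suffice, and by elementarity these can be taken in $N$. So there is such a $(\beta,t,\tau)\in N$ with $s\wedge t\ne0$.

The countable set given by Lemma \ref{lm:real}(ii) for $a_\beta\le a_\alpha$ and $t$ can be chosen in $N$. It is then disjoint from $u$. Hence some non-zero $t'\le s\wedge t$ forces $u\cap\dom\dot p_\beta=\emptyset$. Since $u\cap\dom\tau=\emptyset$, the triple $(\beta,t',\sigma\cup\tau)$ extends both $(\alpha,s,\sigma)$ and $(\beta,t,\tau)$.
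\end{proof}

\begin{claim}\label{cl:2}
Let $G$ be $B_\delta$-generic, and let $r$ be a partial function on $X_\delta$ with $c_\delta\sub r=^*p_\delta$. Then there is $(\alpha,s,\sigma)\in D\cap N$ such that $s\in G$, $p_\alpha[\sigma]\sub r$ and $u_\sigma\cap\dom r=\emptyset$.
\end{claim}

\begin{proof}
Patterns from $D\cap N$ have their domains in $K_\delta$. So by (\ref{eq:outside}) and $c_\delta\sub r$, only $r\rs K_\delta$ matters. We may therefore assume $r=p_\delta[\rho]$ for a pattern $\rho$ with domain $w\sub K_\delta$. We argue by density in $\LL_\delta$.

Let $\ell=(\alpha,s,\sigma)$ force $\dot c_\delta\sub\dot p_\delta[\rho]$. By Lemma \ref{lm:ext}(ii) we may assume $w\sub K_\alpha$. We may also assume $w\sub\dom\sigma$: decide $p_\alpha[\sigma]\rs w$ and record it in $\sigma$, with $*$ at the undefined points. Let $\sigma'$ agree with $\rho$ on $w$ and with $\sigma$ elsewhere. Since the middle coordinate of $\ell$ can be strengthened freely, $s$ forces $\dot c_\alpha\rs w\sub\rho$. So $(\alpha,s,\sigma')$ is a condition. By Claim \ref{cl:1}, it has an extension $(\beta,t,\tau')\in\LL_\delta$ which lies below some $d\in D\cap N$.

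Let $\tau$ agree with $\sigma$ on $w$ and with $\tau'$ elsewhere. As $c_\beta$ and $c_\alpha$ coincide on $w$, the triple $(\beta,t,\tau)$ is a condition, and it extends $\ell$. By (\ref{eq:forces}), it forces
\[
t\in\dot G,\qquad\dot p_\beta[\tau']\sub\dot p_\delta[\rho],\qquad u_{\tau'}\cap\dom\dot p_\delta[\rho]=\emptyset.
\]
Thus it forces that $d$ is as required.
\end{proof}

Let $(\beta,t,\tau)\in\LL_{\omega_1}$ be arbitrary; we may assume $\beta\ge\delta$. Take a $B_\delta$-generic $G$ with $t\in B_\beta/G$, and let $r=^*p_\delta$ be given by Lemma \ref{lm:real}(i). Since $t$ forces $\dot c_\delta\sub\dot p_\beta[\tau]$, the defining property of $r$ implies $c_\delta\sub r$.

Let $(\alpha,s,\sigma)\in D\cap N$ be given by Claim \ref{cl:2}. Applying the property of $r$ to $u_\sigma$, we obtain a non-zero $t'\le s\wedge t$ in $B_\beta$ which forces
\[
\dot p_\alpha[\sigma]\sub\dot p_\beta[\tau]\quad\text{and}\quad u_\sigma\cap\dom\dot p_\beta[\tau]=\emptyset.
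\]
It follows that $\sigma\cup\tau$ is a pattern and that $t'$ forces $\dot p_\beta[\sigma\cup\tau]=\dot p_\beta[\tau]$. Hence $(\beta,t',\sigma\cup\tau)$ extends both $(\beta,t,\tau)$ and $(\alpha,s,\sigma)$. This proves Lemma \ref{lm:ccc}.
\end{proof}

\begin{lemma}\label{lm:limit}
The limit $a_\varepsilon$ is a condition in $\C$ below every $a_\alpha$, $\alpha<\varepsilon$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:ccc} and $\mathsf{CH}$, $|B_\varepsilon|\le\omega_1$. So we can realize $B_\varepsilon$ on a subset of $\omega_2$, extending all the $B_\alpha$. Lemma \ref{lm:ext}(ii) and (\ref{eq:forces}) give $p_\alpha\sub^*p_\varepsilon$.

To check (\ref{eq:large}), let $\dot{\mathcal F}$ be a $B_\alpha$-name for a subset of $[X_\alpha]^{<\omega}$ and let $v$ be finite. Let $(\beta,t,\tau)$ be a condition such that $\beta\ge\alpha$ and $t$ forces that $\dot{\mathcal F}$ is $\dot p_\alpha$-large. As $a_\beta\le a_\alpha$, there are $t'\le t$ and a finite $u$ disjoint from $v\cup\dom\tau$ such that $t'$ forces $u\in\dot{\mathcal F}$ and $u\cap\dom\dot p_\beta=\emptyset$. Then $(\beta,t',\tau\cup(u\times\{*\}))$ extends $(\beta,t,\tau)$ and forces $u\cap\dom\dot p_\varepsilon=\emptyset$.

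Applying this to the family of singletons of a column, we see that $p_\varepsilon$ is undefined at infinitely many of its points.
\end{proof}

We can thus build a tower of length $\omega_1$ from any $a_0$. At successor steps we may choose any $a_{\alpha+1}\le a_\alpha$, and we may put any countable subset of $X_{\alpha+1}$ into $K_{\alpha+1}$. Clause (iv) of Definition \ref{def:tower} is arranged by bookkeeping. Meeting a given dense open set at each step and passing to the limit, we conclude:

\begin{lemma}\label{lm:dist}
$\C$ adds no new $\omega_1$-sequences.
\end{lemma}

\subsection{Adding the reals}

Let $\G$ be $\C$-generic. By Lemma \ref{lm:dist}, any $\omega_1$ many members of $\G$ have a common extension in $\G$. Therefore $B^*=\bigcup_{a\in\G}B_a$ is a complete ccc Boolean algebra of size at most $\omega_2$, with every $B_a$, $a\in\G$, as a complete subalgebra. Let $W$ be a generic extension of $V[\G]$ by $B^*$. It has the same cofinalities as $V$, and satisfies $2^{\omega_1}=\omega_2$.

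\begin{definition}
In $W$, let $\Q$ be the set of partial functions $q$ from $\Omega$ to $2$ such that $q\sub^*p_a$ for some $a\in\G$, ordered by reverse inclusion.
\end{definition}

$\Q$ is closed under restrictions and finite changes. Two conditions disagree at only finitely many points, and if they disagree nowhere, their union is a condition.

\begin{lemma}\label{lm:fusion}
In $W$, let $D_\zeta$, $\zeta<\omega_1$, be dense open subsets of $\Q$, and let $b\in\G$. There is $a\le b$ in $\G$ with the following property. For every $\zeta<\omega_1$ and every finite $v\sub X_a$ there is a finite $w$, with $v\sub w\sub X_a$, such that $p_a[\eta]\in D_\zeta$ for all $\eta:w\to2$.
\end{lemma}

\begin{proof}
In $W$, for every $q\in\Q$, finite $w\sub\Omega$ and $\zeta<\omega_1$ there is $d\in\Q$ such that
\begin{equation}\label{eq:d}
q\rs(\Omega\setminus w)\sub d,\quad w\cap\dom d=\emptyset,\quad d\cup\eta\in D_\zeta\text{ for all }\eta:w\to2.
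\end{equation}
To find it, go through the finitely many $\eta$. Each time add $\eta$, extend into $D_\zeta$, and remove $w$ from the domain.

Work in $V$, with $\C*\dot B^*$-names for the $D_\zeta$ which are forced to be dense open. Given $a_0\in\C$, we build a tower of length $\omega_1$ starting with $a_0$ whose limit $a$ forces that $a$ has the stated property. By density, this suffices.

Suppose $a_\alpha$ and $K_\alpha$ are given. In $V[\G]$, where $a_\alpha\in\G$, choose for all $\zeta\le\alpha$ and finite $w\sub K_\alpha$ a $B^*$-name $\dot d^\alpha_{\zeta,w}$ for a condition which satisfies (\ref{eq:d}) with $q=p_\alpha$. There are countably many such names. By the ccc and the directedness of $\G$, there is $a'\le a_\alpha$ in $\G$ such that each of them is forced to have its domain in $X_{a'}$ and to be almost included in $\dot p_{a'}$. Each name is then determined by $\omega_1$ many Boolean values. After strengthening $a'$, they are all $B_{a'}$-names, and they lie in $V$ by Lemma \ref{lm:dist}.

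So in $V$ we can choose $a_{\alpha+1}\le a_\alpha$ and $B_{\alpha+1}$-names $\dot d^\alpha_{\zeta,w}$ for partial functions on $X_{\alpha+1}$ which are almost included in $\dot p_{\alpha+1}$, and for which $a_{\alpha+1}$ forces (\ref{eq:d}). Using the ccc, choose $K_{\alpha+1}$ so large that it is also forced to include the domains of all the finite sets $\dot d^\alpha_{\zeta,w}\setminus\dot p_{\alpha+1}$.

Let $a$ be the limit of the tower. Fix $\zeta<\omega_1$ and a finite $v\sub X_a$. Every condition of $\LL_{\omega_1}$ has an extension $(\alpha,s,\sigma)$ with $\alpha\ge\zeta$ and $v\sub\dom\sigma\sub K_\alpha$. Indeed, choose $\alpha$ so that $K_\alpha$ includes $v$ and the domain of the given pattern. The proof of Lemma \ref{lm:ext}(ii) raises the index to $\alpha$ adding only points of $K_\alpha$ to the pattern. Then record the values on $v$ as in Claim \ref{cl:2}.

Put $w=\dom\sigma$ and $\dot d=\dot d^\alpha_{\zeta,w}$. Let $t\le s$ in $B_{\alpha+1}$ decide $\dot d\setminus\dot p_{\alpha+1}$ to be $\rho$, and let $\tau=\sigma\cup\rho$. Then $\dom\tau\sub K_{\alpha+1}$. Moreover $t$ forces that $\dot p_{\alpha+1}[\tau]$ includes $\dot d$, hence $\dot p_\alpha[\sigma]$, and hence $\dot c_{\alpha+1}$. So $(\alpha+1,t,\tau)$ extends $(\alpha,s,\sigma)$. It forces $\dot d\sub\dot p_a$, and therefore $\dot p_a[\eta]\supseteq\dot d\cup\eta\in\dot D_\zeta$ for all $\eta:w\to2$. Such conditions are dense in $B_a$, as required.
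\end{proof}

\begin{lemma}\label{lm:Q}
In $W$, the following hold:
\begin{compactenum}[(i)]
\item $\Q$ is $\omega_2$-cc.
\item $\Q$ forces that for every $f:\omega_1^W\to\mathrm{Ord}$ there is a sequence of finite sets $\langle S_\zeta\mid\zeta<\omega_1^W\rangle\in W$ with $f(\zeta)\in S_\zeta$ for all $\zeta$.
\item $\Q$ preserves cofinalities and forces $\dd=\omega_2$ and $2^\omega\ge\lambda$.
\end{compactenum}
\end{lemma}

\begin{proof}
(i) Let $D$ be the set of conditions below a member of a given maximal antichain, and let $a$ be given by Lemma \ref{lm:fusion} for $D$. For $q\in\Q$, let $v$ be the finite set on which $q$ and $p_a$ disagree, and take the corresponding $w$. If $\eta:w\to2$ is compatible with $q$, then so is $p_a[\eta]\in D$. Thus $D$ has a predense subset of size at most $\omega_1$, and the antichain has size at most $\omega_1$.

(ii) Let $\dot f$ be a name for such a function and let $q\in\Q$. Let $D_\zeta$ consist of the conditions deciding $\dot f(\zeta)$. Apply Lemma \ref{lm:fusion} to get $a$, with $q\sub^*p_a$ and $\dom q\sub X_a$. Put $v=\dom(q\setminus p_a)$ and $q^*=p_a[q\rs v]$, so that $q^*$ extends $q$. For each $\zeta$, with the corresponding $w\supseteq v$, the finitely many conditions $p_a[\eta]$ are predense below $q^*$. So $q^*$ leaves only finitely many possibilities for $\dot f(\zeta)$.

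(iii) Cofinalities are preserved by (i) and (ii). By (ii), $({}^{\omega_1}\omega)^W$ is a dominating family of size $\omega_2$. No condition is defined on a whole column. So by density, the restrictions of the generic function to the columns are $\lambda$ distinct reals.
\end{proof}

\section{Compactness at $\omega_3$}\label{sec:B}

We now prove Theorem \ref{th:B}. Assume $\mathsf{GCH}$, let $\lambda$ be weakly compact, and let $\G$, $B^*$, $W$ and $\Q$ be as in Section \ref{sec:small}.

\subsection{Definition of forcing}

For $\gamma\le\lambda$, restriction to $\gamma\times\omega$ and to its complement factors $\Q$ as a product $\Q_\gamma\times\Q^\gamma$.

\begin{definition}
In $W$, let $\M_\gamma$ consist of the pairs $(q,m)$ such that:
\begin{itemize}
\item $q\in\Q_\gamma$;
\item $m$ is a function defined on at most $\omega_1$ many cardinals in $[\omega_2,\gamma)$, and each $m(\alpha)$ is a nice $\Q_\alpha$-name for a condition in $\mathrm{Add}(\omega_2,1)$.
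\end{itemize}
Let $(q',m')\le(q,m)$ iff $q'\supseteq q$, $\dom m'\supseteq\dom m$, and $q'\rs(\alpha\times\omega)$ forces $m'(\alpha)\le m(\alpha)$ for all $\alpha\in\dom m$.
\end{definition}

The final model is $W[\M_\lambda]$. Let $\gamma\le\lambda$ be inaccessible in $V$. In $W$, $\gamma$ is regular and $\mu^{\omega_1}<\gamma$ for all $\mu<\gamma$. The conditions of $\Q$ have size at most $\omega_1$, and $\Q$ is $\omega_2$-cc and factors as above. So the usual analysis of Mitchell forcing (see \cite{Abr}, and \cite[Section 4.1]{HS}) gives:

\begin{compactenum}[(M1)]
\item $\M_\gamma$ is $\gamma$-Knaster and projects onto $\Q_\gamma$. It is a projection of the product of $\Q_\gamma$ with an $\omega_2$-closed term forcing. By Easton's lemma, all $\omega_1$-sequences of ordinals in $W[\M_\gamma]$ lie in $W[\Q_\gamma]$. In $W[\M_\gamma]$, $\omega_1$ and $\omega_2$ are preserved and $2^\omega=2^{\omega_1}=\omega_3=\gamma$.
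\item If $\gamma<\lambda$, then over $W[\M_\gamma]$ the quotient $\M_\lambda/\M_\gamma$ is a projection of a product $\Q^\gamma\times\T^\gamma$. In $W[\M_\gamma]$, $\Q^\gamma$ is $\omega_2$-cc and $\T^\gamma$ is $\omega_2$-closed.
\end{compactenum}

By (M1) and Lemma \ref{lm:Q}, the final model has the required cardinal arithmetic and satisfies $\dd=\omega_2$. Moreover, each of its sets of ordinals of size $\omega_1$ is covered by a set of size $\omega_1$ in $V$. In particular, an ordinal has cofinality below $\omega_2$ in the final model iff it does in $V$.

\subsection{The quotient of the preparation}

Since $\C_\lambda$ has size $\lambda$, it contributes to the quotient as well. Let $\gamma<\lambda$ be inaccessible. For $b\in\C_\lambda$, let $b\rs\gamma\in\C_\gamma$ be obtained by keeping $B_b$ and restricting $X_b$ and $\dot p_b$ to $\gamma\times\omega$.

\begin{lemma}\label{lm:quot}
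The map $b\mapsto b\rs\gamma$ is a projection. If $\G_\gamma$ is the induced generic filter and $\D=\C_\lambda/\G_\gamma$, then $\D\times\D$ is $\omega_3$-cc in $V[\G_\gamma]$.
\end{lemma}

\begin{proof}
The map is order preserving. Given $a\le b\rs\gamma$ in $\C_\gamma$, let
\[
b'=\bigl(B_a,\;X_a\cup X_b,\;\dot p_a\cup\dot p_b\rs(X_b\setminus(\gamma\times\omega))\bigr).
\]
Then $b'\rs\gamma=a$. To see that $b'\le b$, only (\ref{eq:large}) needs an argument. Let $\mathcal F\sub[X_b]^{<\omega}$ be $p_b$-large in the extension by $B_b$, and let $v$ be finite. The family
\[
\{u\cap(\gamma\times\omega)\mid u\in\mathcal F,\ u\cap(\dom p_b\cup v)=\emptyset\}
\]
lies in the same model and is $p_{b\rs\gamma}$-large. So it is $p_a$-large, and some $u\in\mathcal F$ misses $\dom p_{b'}\cup v$.

It follows that the triples $(a,b_1,b_2)$ with $b_1\rs\gamma=b_2\rs\gamma=a$ are dense in $\C_\gamma*(\dot\D\times\dot\D)$. As in Lemma \ref{lm:cc}, among $\omega_3$ of them there are two, $(a,b_1,b_2)$ and $(a',b_1',b_2')$, for which $b_1\cup b_1'$ and $b_2\cup b_2'$ are defined. Then $(a\cup a',b_1\cup b'_1,b_2\cup b'_2)$ extends both. So this iteration is $\omega_3$-cc.
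\end{proof}

The filters $\G_\gamma$ and $\G$ give the same algebra $B^*$, and $\Q_\gamma$ is the poset which Section \ref{sec:small} defines from $\G_\gamma$. By the $\omega_2$-cc, the conditions of $\M_\gamma$ are coded by $\omega_1$-sequences. So $B^**\dot\M_\gamma$ is the same in $V[\G_\gamma]$ and in $V[\G]$. Put
\[
\R_\gamma=\C_\gamma*\dot B^**\dot\M_\gamma,
\]
and define $\R_\lambda$ in the same way. By the product lemma, $W[\M_\gamma]$ is a generic extension of $V[\R_\gamma]$ by $\D$. Since $|B^*|<\gamma$ and $\M_\gamma$ is $\gamma$-Knaster, Lemma \ref{lm:quot} gives
\begin{equation}\label{eq:square}
\D\times\D\text{ is $\gamma$-cc in }V[\R_\gamma].
\end{equation}
The forcing $\R_\lambda$ is $\lambda$-cc. Passing to dense sets, we view it as a subset of $V_\lambda$ such that $\R_\lambda\cap V_\gamma=\R_\gamma$ for all inaccessible $\gamma<\lambda$.

\subsection{Tree property}

\begin{lemma}
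$\TP(\omega_3)$ holds in $W[\M_\lambda]$.
\end{lemma}

\begin{proof}
Suppose some condition of $\R_\lambda$ forces that $\dot T$ is a $\lambda$-Aronszajn tree, and work below it. By $\Pi^1_1$-indescribability there is an inaccessible $\gamma<\lambda$ such that $T\rs\gamma$ belongs to $V[\R_\gamma]$ and is a $\gamma$-Aronszajn tree there.

By (\ref{eq:square}) and Fact \ref{f:branch}(i), it is still Aronszajn in $W[\M_\gamma]$, where $\gamma=\omega_3=2^{\omega_1}$. By Fact \ref{f:branch}(ii) and (iii), it gains no cofinal branch when we force with $\Q^\gamma$ and then with $\T^\gamma$. By (M2), it has none in $W[\M_\lambda]$. But any node on level $\gamma$ of $T$ determines such a branch, a contradiction.
\end{proof}

\subsection{Stationary reflection}

\begin{lemma}
$\SR(\omega_3)$ holds in $W[\M_\lambda]$.
\end{lemma}

\begin{proof}
Work below a condition which forces that $\dot S\sub\lambda\cap\cof({<}\omega_2)$ is stationary. By $\Pi^1_1$-indescribability there is an inaccessible $\gamma<\lambda$ such that $S\cap\gamma$ belongs to $V[\R_\gamma]$ and is stationary there. By (\ref{eq:square}), it is stationary in $W[\M_\gamma]$, where it is a subset of $\omega_3\cap\cof({<}\omega_2)$.

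By Fact \ref{f:branch}(iv), it remains stationary after forcing with $\T^\gamma$. In that extension $\cf(\gamma)\ge\omega_2$, and $\Q^\gamma$ is $\omega_2$-cc by Easton's lemma. So $\Q^\gamma$ also preserves its stationarity. By (M2), $S\cap\gamma$ is stationary in $W[\M_\lambda]$, where $\gamma$ has cofinality $\omega_2$.
\end{proof}

This completes the proof of Theorem \ref{th:B}. By Theorem \ref{th:A}, the final model satisfies $\Tr$. So $\CC$ fails in it, and $\omega_1$ carries no saturated ideal.

\section{Open questions}\label{sec:open}

The proof of Lemma \ref{lm:main} uses covering to collect the earlier guesses into a single element of $M$.

\begin{question}
Does $\CC$ imply $\dd\ge2^\omega$ without any assumption on covering numbers?
\end{question}

The argument for ultrafilters needs the sets $A_i$ to be stationary, and it needs $\Tr(U)$ to fail.

\begin{question}
Is $\CC$, or the saturation of the non-stationary ideal on $\omega_1$, consistent with $\mathfrak u(\omega_1)<2^{\omega_1}$?
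\end{question}

The last question is the counterpart at $\omega_1$ of the final question of \cite{HS}.

\begin{question}
Is $\dd=\omega_2<2^{\omega_1}$ consistent with the tree property at $\omega_2$?
\end{question}

\end{document}
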